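\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks
\setlist[enumerate,1]{label=\textup{(\arabic*)},leftmargin=*,itemsep=4pt}

\title[Modified scattering for large data]
{Large-data modified scattering for the defocusing long-range NLS
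and Hartree equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B40, 49Q22}
\keywords{Defocusing NLS, Hartree equation, modified scattering,
large data, optimal transport}

\begin{document}
\begin{abstract}
We prove modified scattering for the defocusing Schr\"odinger equation
with the critical long-range nonlinearity $|u|^{2/d}u$, in every
dimension $d$ and for every datum with $u_0\in H^1$ and $xu_0\in L^2$.
The convergence holds in $H^1$, and at a polynomial rate in $L^2$.
The same is true for $|u|^{2\sigma}u$ with $7/(8d)<\sigma<1/d$.
We also prove modified scattering in $H^1$ for all such data for the
repulsive Hartree equation with potential $|x|^{-1}$, $d\geq2$.
The main estimate improves the pseudo-conformal bound by a power of
time. It comes from a virial inequality whose multiplier is an optimal
transport map.
\end{abstract}
\maketitle
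\tableofcontents

\section{Introduction}

This paper concerns the behavior as $t\to+\infty$ of solutions to
\begin{equation}\label{eq:nls}
\begin{cases}
 \ii\partial_tu+\frac12\Delta u=\Phi[|u|^2]\,u,\\
 u(0)=u_0\in\Sigma=\{f\in H^1(\R^d):xf\in L^2(\R^d)\},
\end{cases}
\qquad (t,x)\in\R\times\R^d,
\end{equation}
with one of the two repulsive interactions
\begin{align}
 \Phi[\rho]&=\rho^\sigma,& d&\geq1,\quad 0<\sigma\leq1/d,&
       \kappa&=d\sigma,\tag{P}\label{eq:P}\\
 \Phi[\rho]&=|x|^{-1}*\rho,& d&\geq2,& \kappa&=1.\tag{H}\label{eq:H}
\end{align}
On a freely spreading wave the potential $\Phi[|u|^2]$ has size
$t^{-\kappa}$, which is not integrable. One therefore expects a free
wave with a divergent phase correction. We ask whether this describes
every solution, however large the datum.

\subsection{The defocusing equations}

Problem \eqref{eq:nls} has a unique solution $u\in C(\R;\Sigma)$,
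and its mass and energy are conserved; see
\cite[Chapters~4, 6 and~7]{Cazenave}. The basic source of large-data
decay is the pseudo-conformal law of Ginibre and Velo \cite{GV79},
\cite[\S7.2]{Cazenave}. With $J=x+\ii t\nabla$, it gives
\begin{equation}\label{eq:classical}
 \sup_{t\geq1}t^{\kappa-2}\|Ju(t)\|_2^2
 +\int_1^\infty t^{\kappa-3}\|Ju(t)\|_2^2\dd t<\infty .
\end{equation}
In the short-range case $\kappa>1$, Tsutsumi and Yajima \cite{TY} used
this law to show that all solutions are asymptotically free in $L^2$.
See \cite{HT} for Hartree equations and \cite{BGTV} for convergence in
$H^1$. For $\kappa\leq1$, nonzero solutions are not asymptotically
free \cite{Barab,HT}.

\subsection{Long-range scattering}

Let $\F$ be the unitary Fourier transform. We define the Fourier
profile $F$, the ray profile $G$ and the clock $\Omega$ by
\begin{equation}\label{eq:profiles}
 F(t)=\F e^{-\ii t\Delta/2}u(t),\quad
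 u(t,x)=\frac{e^{\ii|x|^2/2t}}{(\ii t)^{d/2}}\,G\Bigl(t,\frac xt\Bigr),
 \quad \Omega(t)=\int_1^tr^{-\kappa}\dd r .
\end{equation}
Thus $\Omega(t)=\log t$ in the critical case $\kappa=1$. Modified
scattering means that, for some fixed $V\in L^2$,
\begin{equation}\label{eq:fixed}
 \bigl\|F(t)-Ve^{-\ii\Omega(t)\Phi[|V|^2]}\bigr\|_2\longrightarrow0 .
\end{equation}
Such a $V$ is unique, since \eqref{eq:fixed} determines first $|V|$
and then $V$.

Solutions with a prescribed small profile were constructed by Ozawa
\cite{Ozawa} and Ginibre and Ozawa \cite{GO}. Large prescribed profiles
were treated by Ginibre and Velo \cite{GV00} for Hartree equations, and
by Kawamoto and Mizutani \cite{KM1,KM2} for critical and subcritical
powers on the line. These works solve the equation from $t=+\infty$.

For the Cauchy problem with $\kappa=1$, Hayashi and Naumkin \cite{HN}
proved modified scattering for small data, for \eqref{eq:P} with
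$d\leq3$ and for \eqref{eq:H}; see also \cite{KP}. Cazenave and Naumkin
\cite{CN} treated, in all dimensions, a class of nonvanishing data
carrying a strong quadratic oscillation. For arbitrary data in $\Sigma$,
Deift and Zhou \cite{DZ} solved the integrable case $d=\sigma=1$.
Georgiev and Ozawa \cite{GeO} obtained completeness results for $d=1,2$
under a hypothesis on the $L^\infty$ norm of the solution. Without such
a hypothesis, Carles, Carrapatoso and Hillairet \cite{CCH} showed that
the rescaled density has a weak limit. To our knowledge,
\eqref{eq:fixed} for all data in $\Sigma$ was open in every
nonintegrable case.

Our starting point is the work of Chen \cite{Chen} on the integrable
equation with $L^2$ data. There the ray profile is shown to be almost
constant on the stationary scale $t^{-1/2}$. Its modulus is identified
on that scale, conservation of mass turns this into strong convergence,
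and the phase is treated afterwards. We carry out this scheme without a
scattering transform.

\subsection{Statement of the results}

\begin{theorem}[Modified scattering for power nonlinearities]\label{thm:power}
Consider \eqref{eq:P} with $d\geq1$ and $\frac7{8d}<\sigma\leq\frac1d$.
For every $u_0\in\Sigma$ there is $V\in L^2\cap L^{2+2\sigma}$, with
$\|V\|_2=\|u_0\|_2$ and $\xi V\in L^2$, such that the following hold.
\begin{enumerate}
\item For every $0<\varepsilon<(8\kappa-7)/24$ and $t\geq1$,
\[
 \bigl\|F(t)-Ve^{-\ii\Omega(t)|V|^{2\sigma}}\bigr\|_2
 +\bigl\|G(t)-Ve^{-\ii\Omega(t)|V|^{2\sigma}}\bigr\|_2
 \leq C_{u_0,\varepsilon}\,t^{-\varepsilon}.
\]
\item As $t\to+\infty$,
\begin{equation}\label{eq:H1}
 \bigl\|u(t)-e^{\ii t\Delta/2}\F^{-1}
 \bigl(Ve^{-\ii\Omega(t)\Phi[|V|^2]}\bigr)\bigr\|_{H^1}\longrightarrow0 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}[Modified scattering for the Hartree equation]\label{thm:hartree}
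Consider \eqref{eq:H} with $d\geq2$. For every $u_0\in\Sigma$ there is
$V\in L^2$, with $\|V\|_2=\|u_0\|_2$ and $\xi V\in L^2$, for which
\eqref{eq:fixed} and \eqref{eq:H1} hold.
\end{theorem}

For $d=3$ this is the repulsive Schr\"odinger--Poisson system.
Theorem~\ref{thm:power} depends on the following estimate.

\begin{theorem}[A power gain in the pseudo-conformal bound]\label{thm:gain}
Consider \eqref{eq:P} with $1/\sqrt2\leq\kappa\leq1$. For every
$u_0\in\Sigma$ and every $\beta<(2\kappa-1)/3$,
\[
 \int_1^\infty t^{\beta-2}\|Ju(t)\|_2^2\dd t<\infty .
\]
\end{theorem}

\subsection{Comments on the results}

\noindent\textit{The size of the gain.}
Estimate \eqref{eq:classical} is the case $\beta=\kappa-1$. At the
critical power it allows $\|Ju\|_2$ to grow almost like $t^{1/2}$.
Theorem~\ref{thm:gain} lowers the exponent, in the mean, to any number
above $1/3$.

\smallskip
\noindent\textit{The weight.}
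Some localization is necessary. For $d=\sigma=1$, Chen
\cite[Theorem~1.1]{Chen} constructed a datum in
$L^1\cap\bigcap_mH^m$ for which \eqref{eq:fixed} fails.

\smallskip
\noindent\textit{What is not proved.}
We do not obtain the decay $\|u(t)\|_\infty\lesssim t^{-d/2}$, nor
convergence of the profile in $\Sigma$. In particular, we do not assert
that $V$ has the regularity required in the constructions of wave
operators cited above. We do not claim that $7/8$ is optimal.

\subsection{Strategy of the proof}

We use the time variable $s=1/t$ and write $K=\|Ju\|_2^2=\|\nabla G\|_2^2$.
When $\int_0^sK$ is small, $G$ is almost constant on the scale $\sqrt s$
at most times near $s$, and its density moves by less than $\sqrt s$
during the rest of the evolution. This freezes the amplitude, and
replaces the conserved transmission density of \cite{Chen}. We then
compare the solution with a pure phase rotation. Since both have
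constant mass, it suffices to estimate their inner product, as in
\cite{TY}.

For \eqref{eq:H} the potential is smoother than the density, and
\eqref{eq:classical} is enough once concentration of mass is excluded.
An entropy bound does this. It uses only $\int_0^1K<\infty$, the finite
action condition of stochastic mechanics \cite{Carlen}.

For \eqref{eq:P} the phase integrates the amplitude error against
$s^{\kappa-2}\dd s$, so a rate is needed. The pseudo-conformal law
reduces this to an upper bound for the potential energy which has yet
to be released. We obtain that bound by differentiating twice
\[
 \inf_\nu\Bigl\{\tfrac12\cW(|G|^2,\nu)^2
       +\tau(s)\int\frac{\nu^{1+\sigma}}{1+\sigma}\Bigr\},
\]
where $\cW$ is the quadratic Wasserstein distance. This infimum is one
step of the scheme of Jordan, Kinderlehrer and Otto \cite{JKO}. The
pressure term is controlled by McCann's displacement convexity
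\cite{McCann}. The quantum pressure has no sign for a general target
$\nu$. The main observation is that it has the favorable sign for the
minimizing one. We prove this by differentiating the Monge--Amp\`ere
equation twice, a computation which goes back to Caffarelli
\cite{Caf00} and, in integrated form, to Kolesnikov \cite{Kol}.
Related ideas appear in \cite{vR}, where the Schr\"odinger equation is
viewed as Newton's law in Wasserstein space, and in \cite{Serre}, where
transport maps serve as multipliers in gas dynamics.

Section~\ref{sec:frame} contains the estimates common to both equations.
Section~\ref{sec:virial} proves Theorem~\ref{thm:gain}.
Sections~\ref{sec:power} and~\ref{sec:hartree} prove
Theorems~\ref{thm:power} and~\ref{thm:hartree}. The appendix states the
facts from optimal transport that we use.

\subsection{Notation}

We write $A:B=\tr(AB)$ for symmetric matrices and
$\langle g,h\rangle=\int g\bar h$. Implicit constants may depend on
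$d$, $\sigma$, $u_0$ and the exponents $\beta,\varepsilon$. We assume
$m=\|u_0\|_2^2>0$. For two measures of mass $m$, the number $\cW^2$ is
the infimum of $\int\operatorname{dist}(y,y')^2\dd\pi$ over their
couplings $\pi$. Finally,
\[
 f(\rho)=\frac{\rho^{1+\sigma}}{1+\sigma},\qquad p(\rho)=\sigma f(\rho),
 \qquad c(s)=s^{\kappa-2},\qquad \omega(s)=\int_s^1c=\Omega(1/s).
\]

\section{The ray profile at the stationary scale}\label{sec:frame}

\subsection{Conservation laws}

For $0<s\leq1$ put $v(s)=\overline{G(1/s)}$. Then
$v\in C((0,1];\Sigma)\cap C^1((0,1];H^{-1})$ has mass $m$ and solves
\begin{equation}\label{eq:v}
 \ii\partial_sv+\tfrac12\Delta v=c(s)\Phi[|v|^2]v .
\end{equation}
Set
\[
 \rho=|v|^2,\qquad j=\Im(\bar v\nabla v),\qquad
 T=\Re(\nabla v\otimes\nabla\bar v),\qquad
 K(s)=\|\nabla v(s)\|_2^2=\|Ju(1/s)\|_2^2 .
\]
In both cases $\partial_s\rho+\dv j=0$. In case \eqref{eq:P} we also have
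\begin{equation}\label{eq:momentum}
 \partial_sj+\dv T+c\nabla p(\rho)=\tfrac14\nabla\Delta\rho .
\end{equation}
These identities hold in distributions. They follow by mollifying
\eqref{eq:v} in space, because the nonlinearity belongs to
$C((0,1];L^2)$.

Let $P(s)=\int f(\rho)$ in case \eqref{eq:P} and
$P(s)=\frac12\int\Phi[\rho]\rho$ in case \eqref{eq:H}. The
pseudo-conformal law reads
\begin{equation}\label{eq:pc}
 E(s):=\tfrac12s^{2-\kappa}K+P,\qquad
 E'(s)=\tfrac{2-\kappa}2s^{1-\kappa}K .
\end{equation}

\begin{lemma}[Consequences of the pseudo-conformal law]\label{lem:pc}
Let $E_0=\lim_{s\to0}E(s)\geq0$.
\begin{enumerate}
\item The functions $P$, $s^{2-\kappa}K$ and
$A(s)=\int_0^sr^{1-\kappa}K(r)\dd r$ are bounded, and
\begin{equation}\label{eq:excess}
 c\,(P-E_0)-K=\tfrac{2-\kappa}2\,cA-\tfrac32K .
\end{equation}
\item There is a measure $\rho_0$ of mass $m$ such that
\begin{equation}\label{eq:length}
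 \cW(\rho(s),\rho_0)\leq\ell(s):=\int_0^s\sqrt K,\qquad
 \ell(s)^2\leq\kappa^{-1}s^\kappa A(s).
\end{equation}
Moreover $\|\nabla u(t)\|_2^2\to\int|y|^2\dd\rho_0<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integrating \eqref{eq:pc} gives $E=E_0+\frac{2-\kappa}2A\leq E(1)$,
hence the first item. The bound for $\ell$ is Cauchy--Schwarz. Since
$\int|j|^2/\rho\leq K$, \eqref{eq:BB} shows that $\rho(s)$ is Cauchy
for $\cW$ as $s\to0$. This gives $\rho_0$ and the convergence of the
second moments. Finally $\|\nabla u(1/s)\|_2=\|(\ii y+s\nabla)\bar v\|_2$
and $s^2K\to0$.
\end{proof}

\subsection{The amplitude and the phase}

The next two lemmas use only that the potential in \eqref{eq:v} is real.

\begin{lemma}[Freezing of the amplitude]\label{lem:amplitude}
For $0<r<s\leq1$ and $\lambda>0$,
\[
 \bigl\||v(r)|-|v(s)|\bigr\|_2\lesssim
 \lambda\bigl(\sqrt{K(r)}+\sqrt{K(s)}\bigr)+\frac1\lambda\int_r^s\sqrt K .
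\]
\end{lemma}

\begin{proof}
Let $\varphi$ be the probability density proportional to
$e^{-|y|/\lambda}$. Put $a=|v|$ and $\tilde a=(\varphi*\rho)^{1/2}>0$.
The triangle inequality in $L^2(\varphi)$ gives
\[
 |\tilde a(y)-a(y)|^2\leq\int\varphi(z)|a(y-z)-a(y)|^2\dd z,
\]
so $\|\tilde a-a\|_2\lesssim\lambda\sqrt K$. Since
$|\nabla\varphi|\leq\varphi/\lambda$, the continuity equation and
Cauchy--Schwarz give
\[
 2\tilde a|\partial_s\tilde a|\leq\lambda^{-1}\varphi*|j|
 \leq\lambda^{-1}\tilde a\,(\varphi*|\nabla v|^2)^{1/2}.
\]
Thus $\|\partial_s\tilde a\|_2\leq\sqrt K/(2\lambda)$, and we integrate
in time.
\end{proof}

\begin{lemma}[Comparison with a phase rotation]\label{lem:rotation}
Let $0<r<s\leq1$. Suppose that $w\in C^1([r,s];L^2)$ is bounded in $H^1$
and solves $\ii\partial_sw=c\,\Theta w$ with a real function $\Theta$.
Then
\[
 \|v(r)-w(r)\|_2^2\leq\|v(s)-w(s)\|_2^2
 +\int_r^s\Bigl(\sqrt K\,\|\nabla w\|_2
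 +2c\int_{\R^d}|\Phi[\rho]-\Theta|\,|v|\,|w|\Bigr).
\]
\end{lemma}

\begin{proof}
Both $\|v\|_2$ and $\|w\|_2$ are constant. Since $w$ is weakly
continuous in $H^1$, the product rule applies and gives
\[
 \partial_s\langle v,w\rangle=-\tfrac\ii2\langle\nabla v,\nabla w\rangle
 -\ii c\,\langle(\Phi[\rho]-\Theta)v,w\rangle .
\]
Expand $\|v-w\|_2^2$ and integrate.
\end{proof}

\subsection{Return to the Fourier profile}

The explicit kernel of the free group yields
$\overline{F(1/s)}=e^{-\ii s\Delta/2}v(s)$. Since
$|e^{\ii x}-1|^2\leq2|x|$, every $w\in H^1$ satisfies
\begin{equation}\label{eq:fresnel}
 \|F(1/s)-G(1/s)\|_2\leq2\|v(s)-w\|_2+\sqrt s\,\|\nabla w\|_2 .
\end{equation}

\begin{lemma}[Convergence in the energy space]\label{lem:H1}
If $e^{\ii\Omega\Phi[|V|^2]}F$ and $e^{\ii\Omega\Phi[|V|^2]}G$ both
converge to $V$ in $L^2$, then $\|V\|_2=\|u_0\|_2$, $\xi V\in L^2$, and
\eqref{eq:H1} holds.
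\end{lemma}

\begin{proof}
The convergence of $G$ identifies $\rho_0=|V|^2$. By Lemma~\ref{lem:pc},
$\|\xi F(t)\|_2=\|\nabla u(t)\|_2\to\|\xi V\|_2<\infty$. The functions
$\xi e^{\ii\Omega\Phi[|V|^2]}F$ thus converge weakly to $\xi V$ with
convergence of the norms, hence strongly.
\end{proof}

\section{A virial inequality from optimal transport}\label{sec:virial}

In this section the nonlinearity is \eqref{eq:P}, so that
$0<\sigma\leq1/d\leq1$. We first work with smooth positive densities on
a torus, where all derivatives exist and there are no boundary terms.

\subsection{The sign of the quantum pressure}

Let $\T=(\R/n\Z)^d$ and $\eta>0$. For a density $\nu$ of mass $m$ on
$\T$, define
\begin{equation}\label{eq:cP}
 \cP(\nu)=\int_\T f(\nu)+\eta\int_\T\nu\log\frac{\nu|\T|}m
 \geq\int_\T f(\nu).
\end{equation}
The inequality is Jensen's. The entropy term serves only to keep the
minimizers below positive.

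\begin{lemma}[The minimizing target]\label{lem:sign}
Let $\rho>0$ be a smooth density of mass $m$ on $\T$, and let $\tau>0$.
\begin{enumerate}
\item The functional $\frac12\cW(\rho,\cdot)^2+\tau\cP$ has a smooth
positive minimizer $\nu$ among densities of mass $m$.
\item If $\nabla\psi$ is the optimal map from $\rho$ to $\nu$ and
$U=-\log\rho$, then
\begin{equation}\label{eq:sign}
 \int_\T\rho\,D^2U:D^2\psi\geq0 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We use the facts in Lemma~\ref{lem:torus}. The functions of mean zero
with Lipschitz constant at most $\operatorname{diam}\T$ form a compact
convex subset of $C(\T)$. For $\phi$ in this set, define $\nu>0$ by
\begin{equation}\label{eq:EL}
 \tau(\nu^\sigma+\eta\log\nu)+\phi=\text{constant},
\end{equation}
where the constant is the unique one which gives $\nu$ mass $m$. Send
$\phi$ to the Kantorovich potential of $\nu$ with mean zero. This is a
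continuous self-map of the set, so it has a fixed point by Schauder's
theorem. At the fixed point, \eqref{eq:EL} and convexity give
$\tau\cP(\nu')\geq\tau\cP(\nu)-\int\phi(\nu'-\nu)$. Adding
\eqref{eq:subgradient} shows that $\nu$ is a minimizer. It is positive
and Lipschitz. Applying the regularity statement and \eqref{eq:EL} in
turn shows that $\nu$, $\phi$ and $\psi$ are smooth.

For the second item put $W=-\log\nu$ and $M=D^2\psi>0$. Subscripts
denote derivatives, $(\psi^{ij})=M^{-1}$, and repeated indices are
summed. Until the last integral, $W$, $\nu$, $\phi$ and their
derivatives are evaluated at $\nabla\psi(y)$. The Monge--Amp\`ere
equation is $\log\det M=W-U$. Two differentiations give
\begin{equation}\label{eq:twice}
 U_{kl}=-L\psi_{kl}+\tr(M^{-1}M_kM^{-1}M_l)+(M\,D^2W\,M)_{kl},
 \qquad Lh=\psi^{ij}h_{ij}-W_ih_i .
\end{equation}
We have $\rho M^{-1}=\nu\operatorname{cof}M$, and the cofactor matrix
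of a Hessian is divergence free. Hence
$\rho Lh=\partial_j(\rho\psi^{ij}h_i)$.

Multiply \eqref{eq:twice} by $\rho\psi_{kl}$ and integrate. The first
term gives $\int\rho\,\psi^{ij}\psi_{kli}\psi_{klj}\geq0$. The second
term in \eqref{eq:twice} is the Gram matrix of the symmetric matrices
$M^{-1/2}M_kM^{-1/2}$, so its contraction with $M$ is nonnegative.
Therefore
\begin{equation}\label{eq:cubic}
 \int_\T\rho\,D^2U:M\geq\int_\T\rho\,D^2W:M^3 .
\end{equation}

We now use minimality. By \eqref{eq:EL}, $\phi$ equals
$\tau(\eta W-e^{-\sigma W})$ up to a constant. With
$\zeta=\tau(\eta+\sigma\nu^\sigma)$, this gives
\[
 I-M^{-1}=D^2\phi
 =\zeta D^2W-\tau\sigma^2\nu^\sigma\nabla W\otimes\nabla W
 \leq\zeta D^2W .
\]
For $x>0$ we have $x^3-x^2-(1-x^{-1})=(x-1)(x^3-1)/x\geq0$. Applying
this to the eigenvalues of $M$, we find
\[
 D^2W:M^3\geq\zeta^{-1}\tr(M^3-M^2)\geq\zeta^{-1}\tr(I-M^{-1})
 =\zeta^{-1}\Delta\phi .
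\]
Since $\nabla\psi$ pushes $\rho$ to $\nu$, the right side of
\eqref{eq:cubic} is at least
\[
 \int_\T\frac\nu\zeta\,\Delta\phi
 =-\int_\T\nabla\Bigl(\frac\nu\zeta\Bigr)\cdot\nabla\phi .
\]
Here $\nu/\zeta$ is an increasing function of $\nu$ because
$\sigma\leq1$, while $\phi$ is a decreasing function of $\nu$ by
\eqref{eq:EL}. The last expression is thus nonnegative.
\end{proof}

\subsection{The differential inequality}

\begin{proposition}[Transport virial inequality]\label{prop:virial}
Let $\tau\in C^2((0,1))$ be positive, and suppose that
$\tau''+c=q\tau$ with $q\geq0$. There is a locally Lipschitz function
$H$ on $(0,1)$ with the following properties.
\begin{enumerate}
\item It obeys $-E_0\tau\leq H\leq\frac12\ell^2$.
\item In the sense of distributions,
\begin{equation}\label{eq:virial}
 H''-qH\leq K-c\,(P-E_0).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We first average the conservation laws. For an even integer $n$, let
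$S_n$ denote convolution with the Gaussian of variance $1/n$, followed
by summation over all translates by $n\Z^d$. It maps $L^1(\R^d)$ to
smooth functions on $\T=(\R/n\Z)^d$ and preserves integrals. Put
\[
 \rho_n=S_n\rho>0,\qquad b=S_nj/\rho_n,\qquad
 p_n=S_np(\rho)\geq0,\qquad U=-\log\rho_n .
\]
The fields $\rho,j,T,p(\rho)$ are continuous in time with values in
$L^1$. By the conservation laws, $\rho_n$ and $b$ are therefore $C^1$
in time with values in $C^\infty(\T)$.

For $e\in\R^d$, Cauchy--Schwarz gives
$|S_n(\bar v\,e\cdot\nabla v)|^2\leq\rho_nS_n|e\cdot\nabla v|^2$.
Since $\bar v\nabla v=\frac12\nabla\rho+\ii j$, this says that
\begin{equation}\label{eq:reynolds}
 R:=S_nT-\rho_nb\otimes b-\frac{\nabla\rho_n\otimes\nabla\rho_n}{4\rho_n}
 \geq0 .
\end{equation}
The averaged laws are $\partial_s\rho_n+\dv(\rho_nb)=0$ and, by
\eqref{eq:momentum},
\begin{equation}\label{eq:euler}
 \rho_n(\partial_sb+b\cdot\nabla b)
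 =-\dv\bigl(R+c\,p_nI+\tfrac14\rho_nD^2U\bigr).
\end{equation}
The trace of \eqref{eq:reynolds} and the identity
$\int\rho_n\Delta U=\int|\nabla\rho_n|^2/\rho_n$ give
\begin{equation}\label{eq:trace}
 \int_\T\bigl(\rho_n|b|^2+\tr R+\tfrac14\rho_n\Delta U\bigr)=K .
\end{equation}

Take $\eta=1/n$ in \eqref{eq:cP} and define
\[
 \cH_n(s)=\min_\nu\bigl\{\tfrac12\cW(\rho_n(s),\nu)^2+\tau(s)\cP(\nu)\bigr\}
 \geq0 .
\]
A minimizer satisfies $\cP(\nu)\leq\cP(\rho_n(s))$. Locally in time,
$\cH_n$ is thus the infimum of an equicontinuous family, and it is
continuous.

Fix $s_0$, and let $\nu$ and $\psi$ be given by Lemma~\ref{lem:sign} at
that time. Let $Y(s,y)\in\R^d$ be the flow of the periodic field $b$,
with $Y(s_0,y)=y$. It transports $\rho_n(s_0)$ to $\rho_n(s)$. The $C^2$
function
\[
 h(s)=\frac12\int_\T|Y(s,y)-\nabla\psi(y)|^2\rho_n(s_0,y)\dd y
 +\tau(s)\cP(\nu)
\]
therefore satisfies $h\geq\cH_n$, with equality at $s_0$. Write
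$M=D^2\psi$. By \eqref{eq:euler} and an integration by parts, at $s_0$,
\[
 h''=\int_\T\rho_n|b|^2
 +\int_\T\bigl(R+c\,p_nI+\tfrac14\rho_nD^2U\bigr):(I-M)+\tau''\cP(\nu).
\]
We use \eqref{eq:trace}, the inequality $R:M\geq0$, and \eqref{eq:sign}.
They give
\begin{equation}\label{eq:barrier}
 h''\leq K-c\int_\T p_n(\tr M-d)+\tau''\cP(\nu).
\end{equation}

To estimate the pressure term, set
\[
 \mu=\max\Bigl\{\frac{1-(\det M)^{-\sigma}}\sigma,\,-d\Bigr\},\qquad
 e_n=\frac1\sigma\|p_n-p(\rho_n)\|_{L^1(\T)},\qquad
 P_n=\int_\T f(\rho_n).
\]
We have $|\mu|\leq1/\sigma$. Also $\tr M-d\geq\mu$, because $M>0$ and
$\tr M-d\geq\log\det M\geq(1-(\det M)^{-\sigma})/\sigma$. A change of
variables gives $\int f(\nu)=\int f(\rho_n)(\det M)^{-\sigma}$. Hence
\[
 \int_\T p_n(\tr M-d)\geq\int_\T p_n\mu
 \geq\int_\T p(\rho_n)\mu-e_n\geq P_n-\cP(\nu)-e_n .
\]
Insert this in \eqref{eq:barrier} and note that
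$(c+\tau'')\cP(\nu)=q\tau\cP(\nu)\leq q\cH_n$. We obtain
$h''(s_0)\leq g_n(s_0)$ for the continuous function
\[
 g_n=K-cP_n+c\,e_n+q\cH_n .
\]
It follows that $\cH_n''\leq g_n$ in distributions. Indeed, subtract
from $\cH_n$ any second primitive of $g_n+\delta$, with $\delta>0$. The
barriers $h$ show that the difference has no interior local minimum.
Since the affine part of the primitive is arbitrary, the difference is
concave.

It remains to let $n\to\infty$. Let $X$ be the space normed by the sum
of the $L^{1+\sigma}$ norms over the unit lattice cubes. Sobolev's
inequality on each cube gives $\|\rho\|_X\lesssim\|v\|_{H^1}^2$.
Mollifications converge in $X$, and periodization maps $X$ to
$L^{1+\sigma}(\T)$ with norm at most one. After restriction to
$[-n/2,n/2)^d$, we thus have $\rho_n\to\rho$ in $L^{1+\sigma}$, and
similarly $p_n\to p(\rho)$ in $L^1$. Consequently $e_n\to0$ and
$P_n\to P$. The entropy term of $\cP(\rho_n)$ is at most
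$C(P_n+\log n)/n$, so $\cP(\rho_n)\to P$ as well. All these quantities
are bounded locally in $s$, uniformly in $n$.

Since $0\leq\cH_n\leq\tau\cP(\rho_n)$, a subsequence of $\cH_n$ has a
weak-$*$ limit $\cH\geq0$ in $L^\infty_{\rm loc}(0,1)$, and
\[
 \cH''-q\cH\leq K-cP .
\]
In particular $\cH$ has a locally Lipschitz representative. For $r<s$,
use $\rho_n(r)$ as a competitor. The flow of $b$ gives
$\cW(\rho_n(s),\rho_n(r))\leq\ell(s)$, so
\[
 \limsup_n\cH_n(s)\leq\tfrac12\ell(s)^2+\tau(s)P(r).
\]
As $r\to0$ we have $P(r)\leq E(r)\to E_0$. Hence
$\cH\leq\frac12\ell^2+E_0\tau$, and $H=\cH-E_0\tau$ has both properties.
\end{proof}

\subsection{The weighted estimate}

\begin{proof}[Proof of Theorem~\ref{thm:gain}]
We must show that $\int_0^1s^{-\beta}K<\infty$, and may assume
$\beta\geq0$. For $0<\delta\leq1$ set
\[
 \theta(s)=(s+\delta)^{-\beta},\qquad q=\theta''/\theta\geq0,\qquad
 \tau(s)=\theta(s)\int_0^s\theta(r)^{-2}\Bigl(\int_r^1\theta c\Bigr)\dd r .
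\]
Then $\tau''+c=q\tau$. Since $\theta$ is nonincreasing,
$0<\tau(s)\leq\int_0^s\omega$. Let $H$ be given by
Proposition~\ref{prop:virial} and put $Z=H/\theta$. The function $Z$ is
bounded uniformly in $\delta$, and $Z(0+)=0$.

We have $(\theta^2Z')'=\theta(H''-qH)$. By \eqref{eq:virial} and
\eqref{eq:excess}, the function
\[
 \theta^2Z'(s)-\int_s^1\theta\bigl(\tfrac{2-\kappa}2cA-\tfrac32K\bigr)
\]
is nonincreasing. Its average over $(1/2,1)$ with weight $\theta^{-2}$
is bounded uniformly in $\delta$. For almost every $s<1/2$, therefore,
\begin{equation}\label{eq:monotone}
 \theta^2Z'(s)\geq-C+\int_s^1\theta\bigl(\tfrac{2-\kappa}2cA-\tfrac32K\bigr),
\end{equation}
with $C$ independent of $\delta$.

We first prove that $\int_0^1K<\infty$. For $\kappa=1$ this is
Lemma~\ref{lem:pc}. For $\kappa<1$, take $\beta=0$, so that $Z=H$, and
put
\[
 B(s)=\int_s^1K,\qquad
 \gamma=\frac{2-\kappa}{2(1-\kappa)}-\frac32=\frac{2\kappa-1}{2(1-\kappa)} .
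\]
Integration by parts gives
$(1-\kappa)\int_s^1cA=s^{\kappa-1}A(s)-A(1)+B(s)$. Thus
\eqref{eq:monotone} implies
\[
 H'\geq-C+\gamma(\kappa s^{\kappa-1}A+B)=-C+\gamma(s^\kappa A+sB)' .
\]
Note that $sB(s)\leq s^\kappa A(1)\to0$ as $s\to0$. Integrating from
zero and using \eqref{eq:length}, we get
\[
 \gamma(s^\kappa A+sB)\leq Cs+H\leq Cs+\frac{s^\kappa A}{2\kappa}.
\]
The hypothesis $2\kappa^2\geq1$ is equivalent to $\gamma\geq1/(2\kappa)$.
The term containing $A$ is absorbed, and $B$ is bounded.

Now let $0<\beta<(2\kappa-1)/3$. By Fubini's theorem, the integral in
\eqref{eq:monotone} is at least
\[
 \int_s^1K(r)\Bigl[\frac{2-\kappa}2\,r^{1-\kappa}\int_r^1\theta c
 -\frac32\theta(r)\Bigr]\dd r .
\]
For $x\geq1$ we have $\theta(xr)\geq x^{-\beta}\theta(r)$. The bracket
is therefore at least $\theta(r)$ times
\[
 \frac{2-\kappa}2\int_1^{1/r}x^{\kappa-2-\beta}\dd x-\frac32
 \ \xrightarrow[r\to0]{}\ \frac{2-\kappa}{2(1-\kappa+\beta)}-\frac32>0 .
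\]
Consequently, with constants $c_0,C_0>0$ independent of $\delta$,
\[
 \theta^2Z'(s)\geq-C_0+c_0\int_s^1\theta K
 \qquad\text{for almost every }s<1/2 .
\]
If $c_0\int_0^1\theta K>C_0$, then $Z'$ has a positive lower bound near
zero, since $\theta$ is bounded for fixed $\delta$. This contradicts
$Z(0+)=0$ and $Z\leq\ell^2\leq s\int_0^sK=o(s)$. Hence
$\int_0^1\theta K\leq C_0/c_0$. We conclude by letting $\delta\to0$.
\end{proof}

\section{The asymptotic profile for power nonlinearities}\label{sec:power}

We prove Theorem~\ref{thm:power} by working on dyadic time intervals.
Fix $0<\varepsilon<(8\kappa-7)/24$ and put
$\beta=2(1-\kappa)+8\varepsilon$. Then $\beta<(2\kappa-1)/3$. Define
\[
 \delta_n=2^{-\beta n/2},\qquad \Lambda_n=2^{(1-\kappa)n},\qquad
 N_n=2^{\varepsilon n/\sigma},
\]
so that
\begin{equation}\label{eq:balance}
 N_n^{-2\sigma}=\Lambda_nN_n^{2\sigma}\delta_n=2^{-2\varepsilon n}.
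\end{equation}
The number $\delta_n$ measures the amplitude error, $\Lambda_n$ the
increment of the clock, and $N_n$ the height of a truncation.

\subsection{The limiting amplitude}

Theorem~\ref{thm:gain} gives $\int_0^{2^{-n}}K\lesssim\delta_n^2$.
Choose $s_n\in(2^{-n-1},2^{-n}]$ with $K(s_n)\lesssim2^n\delta_n^2$. Set
$I_n=[s_{n+1},s_n]$ and $a_n=|v(s_n)|$. Lemma~\ref{lem:amplitude}, at
the stationary scale $\lambda=2^{-n/2}$, yields
\[
 \||v(r)|-a_n\|_2\lesssim\delta_n+(2^{-n}K(r))^{1/2},\qquad r\in I_n .
\]
Taking $r=s_{n+1}$ shows that $a_n$ has a limit $a_\infty$ in $L^2$.
Summation in $n$ and integration in $r$ give
\begin{equation}\label{eq:amprate}
 \|a_n-a_\infty\|_2\lesssim\delta_n,\qquad
 \int_{I_n}c(r)\,\||v(r)|-a_n\|_2\dd r\lesssim\Lambda_n\delta_n .
\end{equation}
Since $P$ is bounded, the functions $|v(r)|$, $a_n$ and $a_\infty$ are
bounded in $L^{2+2\sigma}$.

\subsection{The limiting phase}

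Let $\chi:[0,\infty)\to[0,1]$ be Lipschitz, equal to one on $[0,1/2]$
and to zero on $[1,\infty)$. For $r\in I_n$ define
\[
 g=\chi(a_n/N_n)v(s_n),\qquad \alpha(r)=\omega(r)-\omega(s_n),\qquad
 w(r)=g\,e^{\ii\alpha(r)a_n^{2\sigma}} .
\]
Then $0\leq\alpha\lesssim\Lambda_n$ and
$\ii\partial_rw=c\,a_n^{2\sigma}w$. The map
$z\mapsto\chi(|z|/N_n)ze^{\ii\alpha|z|^{2\sigma}}$ has Lipschitz
constant at most $C(1+\alpha N_n^{2\sigma})$ on $\C$. This and the
$L^{2+2\sigma}$ bound give
\begin{equation}\label{eq:w}
 \|\nabla w(r)\|_2\lesssim\Lambda_nN_n^{2\sigma}2^{n/2}\delta_n,\qquad
 \|v(s_n)-g\|_2^2\lesssim N_n^{-2\sigma}.
\end{equation}

Let $a$ denote either $|v(r)|$ or $a_\infty$, and put
$a^*=\max\{a,a_n\}$. Since $\sigma\leq1$ and $|g|\leq\min\{N_n,a^*\}$,
\[
 |a^{2\sigma}-a_n^{2\sigma}|\,a^*\leq2|a-a_n|(a^*)^{2\sigma},\qquad
 (a^*)^{4\sigma}|g|^2\leq N_n^{2\sigma}(a^*)^{2+2\sigma}.
\]
By Cauchy--Schwarz,
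\begin{equation}\label{eq:potential}
 \int|a^{2\sigma}-a_n^{2\sigma}|\,a^*|g|\lesssim N_n^\sigma\|a-a_n\|_2 .
\end{equation}
Apply Lemma~\ref{lem:rotation} with $\Theta=a_n^{2\sigma}$. Using
\eqref{eq:balance}--\eqref{eq:potential} and
$\int_{I_n}\sqrt K\lesssim2^{-n/2}\delta_n$, we obtain for all $r\in I_n$
\begin{equation}\label{eq:close}
 \|v(r)-w(r)\|_2^2\lesssim N_n^{-2\sigma}
 +\Lambda_nN_n^{2\sigma}\delta_n^2+\Lambda_nN_n^\sigma\delta_n
 \lesssim2^{-2\varepsilon n}.
\end{equation}
We can replace $a_n$ by $a_\infty$ in the phase at the same cost.
Indeed, \eqref{eq:potential} gives
\[
 \bigl\|w(r)-ge^{\ii\alpha a_\infty^{2\sigma}}\bigr\|_2^2
 \leq2\alpha\int|g|^2|a_\infty^{2\sigma}-a_n^{2\sigma}|
 \lesssim\Lambda_nN_n^\sigma\delta_n\leq2^{-2\varepsilon n}.
\]

It follows that $z(r)=e^{-\ii\omega(r)a_\infty^{2\sigma}}v(r)$ satisfies
$\|z(r)-z(s_n)\|_2\lesssim2^{-\varepsilon n}$ on $I_n$. These bounds are
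summable. Thus $z(r)$ has a limit $\overline V$ in $L^2$, with
$\|z(r)-\overline V\|_2\lesssim r^\varepsilon$ and $|V|=a_\infty$. After
complex conjugation this is the estimate for $G$ in
Theorem~\ref{thm:power}. By \eqref{eq:fresnel}, \eqref{eq:w} and
\eqref{eq:close},
\[
 \|F(1/r)-G(1/r)\|_2\lesssim2^{-\varepsilon n}
 +\Lambda_nN_n^{2\sigma}\delta_n\lesssim r^\varepsilon,
 \qquad r\in I_n .
\]
This is the estimate for $F$. By uniqueness, $V$ does not depend on
$\varepsilon$. Lemma~\ref{lem:H1} supplies the remaining assertions.
\qed

\section{The asymptotic profile for the Hartree equation}\label{sec:hartree}

We now consider \eqref{eq:H}. By Lemma~\ref{lem:pc}, the function $sK$
is bounded and $A(s)=\int_0^sK\to0$ as $s\to0$.

\subsection{Absence of concentration}

The bound on $P$ does not by itself prevent $\rho_0$ from being
singular. We use the entropy instead.

\begin{lemma}[Uniform integrability of the density]\label{lem:entropy}
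For $N>1$,
\[
 \sup_{0<s\leq1}\int(\rho(s)-N)_+\lesssim\frac1{\log N}.
\]
\end{lemma}

\begin{proof}
Define $\Psi$ by $\Psi(0)=0$ and $\Psi'(x)=\min\{\log_+x,\log N\}$. Then
$(x-N)_+\log N\leq\Psi(x)\leq x\log_+x$. The map
$z\mapsto\Psi'(|z|^2)z$ is Lipschitz, so $\Psi'(\rho)v\in H^1$ can be
paired with \eqref{eq:v}. This gives
\[
 \Bigl|\frac{\mathrm d}{\mathrm ds}\int\Psi(\rho)\Bigr|
 =\Bigl|\int_{\{1<\rho<N\}}\frac{j\cdot\nabla\rho}\rho\Bigr|\leq K,
\]
because $|j||\nabla\rho|\leq|j|^2+\frac14|\nabla\rho|^2=\rho|\nabla v|^2$.
Now $\int_0^1K<\infty$, and $\int\rho(1)\log_+\rho(1)<\infty$ by
Sobolev's inequality.
\end{proof}

\subsection{The logarithmic phase}

\begin{proof}[Proof of Theorem~\ref{thm:hartree}]
Write $\Phi(s)=\Phi[\rho(s)]$. It belongs to $C((0,1];L^\infty)$, and
\begin{equation}\label{eq:field}
 \|\nabla\Phi\|_d\lesssim\|\rho\|_{d/(d-1)}\lesssim\|\nabla\rho\|_1
 \lesssim\sqrt K .
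\end{equation}
The first inequality is that of Hardy, Littlewood and Sobolev for
$d\geq3$, and follows from Plancherel's theorem for $d=2$. Let
$S(r)=\int_r^1\Phi(r')\dd r'/r'$. Fix $N>1$ and $s$, and for $r\leq s$
put
\[
 g=v(s)\min\{1,\sqrt N/|v(s)|\},\qquad w(r)=g\,e^{\ii(S(r)-S(s))}.
\]
Then $\ii\partial_rw=c\,\Phi w$ and $|v(s)-g|^2\leq(\rho(s)-N)_+$. The
function $g$ is bounded in $L^2\cap L^\infty$ uniformly in $s$. By
H\"older's inequality and \eqref{eq:field},
\begin{equation}\label{eq:gradw}
 \|\nabla w(r)\|_2\leq\sqrt{K(s)}+C_N\int_r^s\sqrt{K(r')}\,\frac{\mathrm dr'}{r'} .
\end{equation}
Hardy's inequality bounds the $L^2(0,s)$ norm of the last integral by
$2\sqrt{A(s)}$. Lemmas~\ref{lem:rotation} and~\ref{lem:entropy} now give
\begin{equation}\label{eq:hartreeclose}
 \sup_{r\leq s}\|v(r)-w(r)\|_2^2
 \leq\frac C{\log N}+\sqrt{sK(s)A(s)}+2C_NA(s).
\end{equation}
The right side tends to zero if first $s\to0$ and then $N\to\infty$.
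Since $e^{-\ii S(r)}w(r)$ does not depend on $r$, the family
$e^{-\ii S(r)}v(r)$ is Cauchy in $L^2$. Its limit $z_0$ satisfies
$|z_0|^2=\rho_0$.

We next identify the divergent part of $S$. Let $\Phi_0=\Phi[\rho_0]$.
For nonzero $x,x'\in\R^d$,
\[
 \bigl||x|^{-1}-|x'|^{-1}\bigr|
 \leq|x-x'|^{1/2}\bigl(|x|^{-3/2}+|x'|^{-3/2}\bigr),
\]
and $|x|^{-3/2}$ is locally integrable because $d\geq2$. Integrating
against an optimal coupling of $\rho(r)$ and $\rho_0$, we find on every
ball $Q$ that
\[
 \|\Phi(r)-\Phi_0\|_{L^1(Q)}\lesssim_Q\cW(\rho(r),\rho_0)^{1/2}
 \lesssim r^{1/4}.
\]
Hence $S(r)-\omega(r)\Phi_0$ converges almost everywhere to a finite
function $S_0$. By dominated convergence,
$e^{-\ii\omega\Phi_0}v\to\overline V:=e^{\ii S_0}z_0$ in $L^2$, and
$\Phi_0=\Phi[|V|^2]$.

Finally, \eqref{eq:gradw} and Cauchy--Schwarz give
$\sqrt r\,\|\nabla w(r)\|_2\leq\sqrt{rK(s)}+C_N\sqrt{A(s)}$. Insert this
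and \eqref{eq:hartreeclose} in \eqref{eq:fresnel}. Letting $r\to0$, then
$s\to0$, and then $N\to\infty$ shows that $F-G\to0$ in $L^2$. This
proves \eqref{eq:fixed}, and Lemma~\ref{lem:H1} completes the proof.
\end{proof}

\appendix
\section{Facts from optimal transport}

The measures on $\R^d$ of mass $m$ with finite second moment form a
complete metric space for $\cW$, and convergence in this space implies
weak convergence and convergence of the second moments. A weakly
continuous solution of $\partial_s\rho+\dv j=0$ in this space satisfies
\begin{equation}\label{eq:BB}
 \cW(\rho(r),\rho(s))\leq\int_r^s\Bigl(\int\frac{|j|^2}\rho\Bigr)^{1/2}.
\end{equation}
See \cite[Proposition~7.1.5 and Theorem~8.3.1]{AGS}.

The next statement combines the periodic version of Brenier's theorem
\cite{Cordero}, Kantorovich duality and stability \cite[Chapter~1]{San},
and Caffarelli's regularity theory \cite{Caf92,Cordero} followed by
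Schauder estimates.

\begin{lemma}[Transport on a flat torus]\label{lem:torus}
Let $\rho,\nu$ be continuous positive densities of the same mass on $\T$.
\begin{enumerate}
\item There is a convex function $\psi$ on $\R^d$, unique up to a
constant, such that $\psi-|y|^2/2$ is periodic and $\nabla\psi$ pushes
$\rho$ to $\nu$. Moreover $\cW(\rho,\nu)^2=\int_\T|y-\nabla\psi|^2\rho$.
\item Let $\psi^*$ be its Legendre transform. The Kantorovich potential
$\phi=|y|^2/2-\psi^*$ of $\nu$ is periodic, with Lipschitz constant at
most $\operatorname{diam}\T$. Normalized to have mean zero, it depends
continuously on $\nu$ in $C(\T)$. For every density $\nu'$ of the same
mass,
\begin{equation}\label{eq:subgradient}
 \tfrac12\cW(\rho,\nu')^2\geq\tfrac12\cW(\rho,\nu)^2+\int_\T\phi\,(\nu'-\nu).
\end{equation}
\item If $\rho,\nu\in C^{k,\alpha}$ with $k\geq0$ and $0<\alpha<1$, then
$\psi,\psi^*\in C^{k+2,\alpha}_{\rm loc}$. In this case $\nabla\psi$ is
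a diffeomorphism with inverse $\nabla\psi^*$, and
$\nu(\nabla\psi)\det D^2\psi=\rho$.
\end{enumerate}
\end{lemma}

\begin{thebibliography}{99}

\bibitem{AGS}
L. Ambrosio, N. Gigli and G. Savar\'e, \textit{Gradient Flows in Metric
Spaces and in the Space of Probability Measures}, second edition,
Birkh\"auser, 2008.

\bibitem{Barab}
J. E. Barab, \textit{Nonexistence of asymptotically free solutions for a
nonlinear Schr\"odinger equation}, J. Math. Phys. \textbf{25} (1984),
3270--3273.

\bibitem{BGTV}
N. Burq, V. Georgiev, N. Tzvetkov and N. Visciglia, \textit{$H^1$
scattering for mass-subcritical NLS with short-range nonlinearity and
initial data in $\Sigma$}, Ann. Henri Poincar\'e \textbf{24} (2023),
1355--1376.

\bibitem{Caf92}
L. A. Caffarelli, \textit{The regularity of mappings with a convex
potential}, J. Amer. Math. Soc. \textbf{5} (1992), 99--104.

\bibitem{Caf00}
L. A. Caffarelli, \textit{Monotonicity properties of optimal
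transportation and the FKG and related inequalities}, Comm. Math. Phys.
\textbf{214} (2000), 547--563.

\bibitem{Carlen}
E. A. Carlen, \textit{Conservative diffusions}, Comm. Math. Phys.
\textbf{94} (1984), 293--315.

\bibitem{CCH}
R. Carles, K. Carrapatoso and M. Hillairet, \textit{Large-time behavior
of compressible polytropic fluids and nonlinear Schr\"odinger equation},
Quart. Appl. Math. \textbf{80} (2022), 549--574.

\bibitem{Cazenave}
T. Cazenave, \textit{Semilinear Schr\"odinger Equations}, Courant
Lecture Notes in Mathematics, vol. 10, Amer. Math. Soc., 2003.

\bibitem{CN}
T. Cazenave and I. Naumkin, \textit{Modified scattering for the critical
nonlinear Schr\"odinger equation}, J. Funct. Anal. \textbf{274} (2018),
402--432.

\bibitem{Chen}
X. Chen, \textit{Failure of fixed-profile modified scattering and
generalized modified scattering for the 1D defocusing cubic NLS},
preprint (2026), arXiv:2608.02534.

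\bibitem{Cordero}
D. Cordero-Erausquin, \textit{Sur le transport de mesures
p\'eriodiques}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{329}
(1999), 199--202.

\bibitem{DZ}
P. Deift and X. Zhou, \textit{Long-time asymptotics for solutions of the
NLS equation with initial data in a weighted Sobolev space}, Comm. Pure
Appl. Math. \textbf{56} (2003), 1029--1077.

\bibitem{GeO}
V. Georgiev and T. Ozawa, \textit{On completeness of modified wave
operators for defocusing NLS}, preprint (2025), arXiv:2509.15921.

\bibitem{GO}
J. Ginibre and T. Ozawa, \textit{Long range scattering for non-linear
Schr\"odinger and Hartree equations in space dimension $n\geq2$}, Comm.
Math. Phys. \textbf{151} (1993), 619--645.

\bibitem{GV79}
J. Ginibre and G. Velo, \textit{On a class of nonlinear Schr\"odinger
equations. II. Scattering theory, general case}, J. Funct. Anal.
\textbf{32} (1979), 33--71.

\bibitem{GV00}
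J. Ginibre and G. Velo, \textit{Long range scattering and modified wave
operators for some Hartree type equations I}, Rev. Math. Phys.
\textbf{12} (2000), 361--429.

\bibitem{HN}
N. Hayashi and P. I. Naumkin, \textit{Asymptotics for large time of
solutions to the nonlinear Schr\"odinger and Hartree equations}, Amer.
J. Math. \textbf{120} (1998), 369--389.

\bibitem{HT}
N. Hayashi and Y. Tsutsumi, \textit{Scattering theory for Hartree type
equations}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{46} (1987),
187--213.

\bibitem{JKO}
R. Jordan, D. Kinderlehrer and F. Otto, \textit{The variational
formulation of the Fokker--Planck equation}, SIAM J. Math. Anal.
\textbf{29} (1998), 1--17.

\bibitem{KP}
J. Kato and F. Pusateri, \textit{A new proof of long-range scattering
for critical nonlinear Schr\"odinger equations}, Differential Integral
Equations \textbf{24} (2011), 923--940.

\bibitem{KM1}
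M. Kawamoto and H. Mizutani, \textit{Modified wave operators for the
defocusing cubic nonlinear Schr\"odinger equation in one space dimension
with large scattering data}, preprint, arXiv:2506.01871.

\bibitem{KM2}
M. Kawamoto and H. Mizutani, \textit{Large-data modified wave operators
for the defocusing nonlinear Schr\"odinger equation in one space
dimension with subcritical long-range nonlinearity}, preprint (2026),
arXiv:2609.12518.

\bibitem{Kol}
A. V. Kolesnikov, \textit{On Sobolev regularity of mass transport and
transportation inequalities}, Theory Probab. Appl. \textbf{57} (2013),
243--264.

\bibitem{McCann}
R. J. McCann, \textit{A convexity principle for interacting gases}, Adv.
Math. \textbf{128} (1997), 153--179.

\bibitem{Ozawa}
T. Ozawa, \textit{Long range scattering for nonlinear Schr\"odinger
equations in one space dimension}, Comm. Math. Phys. \textbf{139}
(1991), 479--493.

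\bibitem{vR}
M.-K. von Renesse, \textit{An optimal transport view of Schr\"odinger's
equation}, Canad. Math. Bull. \textbf{55} (2012), 858--869.

\bibitem{San}
F. Santambrogio, \textit{Optimal Transport for Applied Mathematicians},
Birkh\"auser, 2015.

\bibitem{Serre}
D. Serre, \textit{Divergence-free positive symmetric tensors and fluid
dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35}
(2018), 1209--1234.

\bibitem{TY}
Y. Tsutsumi and K. Yajima, \textit{The asymptotic behavior of nonlinear
Schr\"odinger equations}, Bull. Amer. Math. Soc. (N.S.) \textbf{11}
(1984), 186--188.

\end{thebibliography}
\end{document}
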